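# Super-Logarithmic Lower Bounds for Dynamic Data Structures with Quantum Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove the first super-logarithmic lower bounds for dynamic data structures whose queries probe memory in superposition. With polylogarithmic word size and update time, 2D range counting requires $\Omega((\lg n/\lg\lg n)^{3/2})$ quantum probes per query, even if only the parity of the count is wanted and the answer may be wrong with constant probability. The same bound holds for rectangle stabbing, range selection and Boolean polynomial evaluation. For range counting with word-size weights and sufficiently long polylogarithmic words, we prove the tight bound $\Theta((\lg n/\lg\lg n)^2)$. Quantum queries therefore give no asymptotic speed-up for that problem.

The main tool is a simulation theorem valid for every dynamic Boolean problem. It turns a data structure with $t_q$ probes per query, run on $\ell$ epochs of updates, into a *static* data structure for one epoch with $O(1+t_q/\sqrt\ell)$ quantum probes and constant advantage. This replaces the small-advantage simulation of Larsen, Weinstein and Yu, and it lifts static quantum lower bounds as a black box.

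## 1 Introduction

Lower bounds in the cell probe model are valued because they do not depend on how a data structure computes. They charge only for access to memory. For dynamic problems, Fredman and Saks [FS89] proved $\Omega(\lg n/\lg\lg n)$, and Pătraşcu and Demaine [PD06] proved $\Omega(\lg n)$. Pătraşcu [Păt07] and Larsen [Lar12] reached $\Omega((\lg n/\lg\lg n)^2)$ for weighted range counting, the former with long words and the latter with logarithmic ones.

Larsen, Weinstein and Yu [LWY18] obtained the first super-logarithmic bound for one-bit answers, namely $\tilde\Omega(\lg^{3/2}n)$. Larsen and Yu [LY23] extended it to directed reachability. Recently Ko [Ko26a, Ko26b, Ko26c] proved $\Omega((\lg n/\lg\lg n)^2)$ for Boolean multiphase problems. Koucký, Loff, Molli and Saks [KLMS26] give evidence that natural proofs cannot go much further.

All these bounds assume that a probe reads one definite cell. A query with quantum access to memory, as in the quantum cell probe model of Sen and Venkatesh [SV01], does not obey this assumption, and classical lower bounds can fail for it. For example, deciding whether a node has a marked ancestor, in a tree of logarithmic depth, takes $\Omega(\lg n/\lg\lg n)$ classical probes [AHR98]. Grover search over the ancestors takes $O(\sqrt{\lg n})$ quantum probes, with one write per update. We know of no earlier super-logarithmic lower bound in the quantum setting for a dynamic problem with polynomially many operations, whatever the size of its answers.

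This paper proves such bounds for all the problems treated in [LWY18] except range median, and a tight bound for the problem of [Păt07].

We state the limits of the results at the outset. We do not prove an $\omega(\lg^2 n)$ bound, which remains the central open problem of the area. For unweighted problems our exponent is $3/2$, and we do not know whether $2$ is correct. Finally, the contents of memory are classical: updates may read in superposition, but they write classical words.

### 1.1 Techniques

**The classical proofs.** The chronogram method [FS89] divides the updates into $\ell\approx\lg n/\lg\lg n$ epochs of geometrically decreasing size. For some epoch $i$, a query makes only about $t_q/\ell$ probes to cells last written in that epoch. Call these probes *hits* and the others *misses*.

A simulator that knows the other epochs, and is told the few cells written after epoch $i$, can answer every miss by itself. It cannot, however, tell a miss from a hit. Cell sampling [PTW10] reveals a small fraction of the cells of the epoch, and the literature differs in how it copes with unrevealed hits:

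- Larsen names queries whose hits were all sampled.
- Larsen, Weinstein and Yu condition on a well-chosen part of the probe sequence, using their Peak-to-Average Lemma.
- Ko lets a second party verify the simulated probe sequence.

Each of these arguments needs a probe sequence. A quantum query has none. It may put a little amplitude on every cell at every step, so that no sample resolves even one query.

#### 1.1.1 Our Techniques

We deal with the misses before any cells are sampled.

**Theorem 1 (Static Simulation, informal).** *Suppose a dynamic Boolean problem has a data structure with $t_q$ quantum probes per query and constant advantage. Among any $\ell$ independent epochs, there is one whose static problem has a data structure with constant advantage and $O(1+t_q/\sqrt\ell)$ quantum probes. Its space is proportional to the number of cells written in that epoch, and it has a header listing the cells written later. With $O(\lg\ell)$ further header bits per cell of the epoch, $O(1+t_q/\ell)$ probes suffice.*

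The quantum counterpart of a probe count is *query weight*, the squared amplitude on a set of addresses summed over time. The hits have weight about $t_q/\ell$ and the misses have weight at most $t_q$.

Consider two instances of the epoch. The algorithm can distinguish them only at an address that is a hit in at least one of them. In the formula for the inner product of the two final states, every surviving term pairs a changed amplitude from one run with an unchanged amplitude from the other. We may therefore multiply the changed amplitudes by $\lambda$ and the unchanged ones by $1/\lambda$ without affecting any inner product. The best $\lambda$ reduces the total weight to about $\sqrt{t_q\cdot t_q/\ell}$. The rescaled vectors can then be turned back into an algorithm. This is our Rebalancing Lemma.

Once the problem is static, cell sampling becomes a statement about polynomials. Keep each cell of the epoch with probability $p$. The advantage of a $D$-probe algorithm is a polynomial in $p$ of degree at most $2D$. It is tiny for small $p$, because a short message cannot predict the answers, and it is constant at $p=1$. Hence $D$ is large.

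**Sources of the ideas.**

- Rescaling two kinds of witnesses against each other is standard for the quantum adversary bound. Lin and Lin [LL16] and Beigi and Taghavi [BT20] showed that a *classical* decision tree with $T$ queries and $G$ wrong guesses can be evaluated with $O(\sqrt{TG})$ quantum queries. The Rebalancing Lemma is a version of this for quantum algorithms. Its proof uses the catalyst construction of Belovs and Yolcu [BY23], developed further in [BJY24].
- Publishing a filter for the written addresses is Pătraşcu's idea [Păt07].
- The polynomial method is from [BBC+01]. Its use for very small success probabilities appears in [KŠW07].
- Hypercontractivity was used against one-way protocols in [GKK+08].
- The hard distributions, the batches of vertex-disjoint paths and the reductions are those of [LWY18], building on [Păt11].

The new ingredients are the simulation theorem, the analysis of batches in the presence of errors, and the resulting lower bounds.

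### 1.2 Applications: New Lower Bounds

Below, $w\ge\lg n$ is the word size and $t_u\geq1$ is the maximum number of cells that an update *writes*. Updates may read as much as they like. Queries make $t_q$ quantum probes and err with probability at most $1/3$.

**Polynomial Evaluation.** We maintain a polynomial of degree at most $n\le2^{d/4}$ over $GF(2^d)$. An update adds a field element to one coefficient. A query asks for the least significant bit of the value at a given point. Classically, [LWY18] proves $\Omega(d\sqrt{\lg n}/\lg^2(wt_u))$ in the following range of parameters.

**Theorem 2.** *If $wt_u\le n^{0.01}$ and $d\le n^{0.4}$, every quantum data structure for least-bit polynomial evaluation has*
$$t_q=\Omega\left(\frac{d\sqrt{\lg n}}{\lg^{3/2}(wt_u)}\right).$$

**Range Counting, Rectangle Stabbing and Range Selection.** In 2D range counting, up to $n$ points are inserted into a grid of side $n^{O(1)}$, and a query counts the points that it dominates. In rectangle stabbing, rectangles are inserted, and a query counts those containing a given point. In range selection, the entries of an array are updated, and a query asks for the position of the $k$-th smallest entry of a subarray.

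**Theorem 3.** *Every quantum data structure for 2D range counting, 2D rectangle stabbing or range selection has*
$$t_q=\Omega\left(\left(\frac{\lg n}{\lg(wt_u)}\right)^{3/2}\right).$$
*This holds even if a query returns only the parity of its answer.*

Classical data structures are a special case. For them, Theorem 3 replaces the denominator $\lg^3(wt_u)$ of [LWY18] by $\lg^{3/2}(wt_u)$ and tolerates errors.

**Weighted Range Counting.** Now each point has a nonnegative weight of $\lfloor w/2\rfloor$ bits, and a query sums the weights of the dominated points.

**Theorem 4.** *Let $\lg^3n\le w\le n$. Every quantum data structure for weighted 2D range counting with $t_u\le w^{1/5}$ has*
$$t_q=\Omega\left(\left(\frac{\lg n}{\lg w}\right)^2\right).$$
*For $w\ge\lg^{20}n$, a deterministic classical data structure attains this bound with $t_u\le w^{1/5}$.*

## 2 Organization

Section 3 defines the model. Section 4 proves the simulation theorem and the quantum form of cell sampling. Section 5 treats polynomial evaluation, the simplest application. Section 6 proves lower bounds for parity searching in Butterfly graphs, and Section 7 derives Theorems 3 and 4 from them.

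## 3 Preliminaries

**The model.** A memory is a function $M:\{0,1\}^w\to\{0,1\}^w$. The initial memory is fixed but arbitrary. All operations share a random string. An update changes at most $t_u$ cells, as an arbitrary function of the operation, the current memory and the random string. This includes updates that read in superposition and then measure.

A query is a quantum algorithm with a finite-dimensional workspace. It alternates arbitrary unitaries with $t_q$ applications of
$$O_M|a,y\rangle=(-1)^{y\cdot M(a)}|a,y\rangle ,$$
and finishes with a measurement. Up to Hadamard gates, $O_M$ is the usual oracle $|a,z\rangle\mapsto|a,z\oplus M(a)\rangle$. Since $y=0$ gives an idle probe, a controlled probe costs one probe.

Boolean answers and outputs are written as $\pm1$. The *advantage* of an algorithm is the expected product of its output and the correct answer. Error $1/3$ gives advantage $1/3$. Our proofs work for any constant advantage $\delta>0$, and hidden constants may depend on $\delta$. Every problem below needs $t_q\ge1$, so a claimed lower bound that is $O(1)$ needs no proof.

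**Query weight.** Let $\psi_0,\dots,\psi_{T-1}$ be the states just before the probes of a run. For a set $F$ of addresses, let $\Pi_F$ project onto the basis states whose address lies in $F$, and put
$$\operatorname{wt}(F)=\sum_{\tau<T}\|\Pi_F\psi_\tau\|^2 .$$
Weight is additive over disjoint sets, and the set of all addresses has weight $T$.

### 3.1 Static schemes and one-way protocols

Let $f(x,q)\in\{\pm1\}$, where the data $x$ and the query $q$ are independent random variables.

**Definition 1.** An *$(H,S,D)$-scheme* for $f$ maps each $x$ to

- a header $h(x)$, taken from a set of size at most $2^H$, and
- a memory $\Delta_x$ with at most $S$ nonzero cells.

For each pair $(h,q)$ it specifies a quantum algorithm that makes $D$ probes. The advantage of the scheme is the advantage of the algorithm for $(h(x),q)$ on the memory $\Delta_x$, averaged over $x$ and $q$.

By perfect hashing [FKS84], such a scheme is an ordinary static data structure with $O(S)$ cells, $O(D)$ probes and a header that is free to read.

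**Definition 2.** Let
$$\operatorname{adv}(f,L)=\max_{\mu,g}\ \mathbb E\,[f(x,q)\,g(\mu(x),q)],$$
where $\mu$ takes at most $2^L$ values and $g$ takes values in $[-1,1]$.

This is the best advantage of a classical one-way protocol with an $L$-bit message. By averaging, shared randomness does not increase it.

For a fixed message $\mu_0$, write $Z_{\mu_0}(x)=\mathbb E_q[f(x,q)g(\mu_0,q)]$. For every $s\ge1$,
$$\mathbb E\,Z_{\mu(x)}(x)\ \le\ \Big(\sum_{\mu_0}\mathbb E\,|Z_{\mu_0}|^s\Big)^{1/s}\ \le\ 2^{L/s}\max_{\mu_0}\|Z_{\mu_0}\|_s. \tag{1}$$

## 4 Static Simulation of Dynamic Data Structures

Let $U_\ell,\dots,U_1$ be independent random sequences of updates, performed in that order and followed by an independent random query $q$. Epoch $U_i$ has $n_i$ updates, and $n_{<i}=\sum_{j<i}n_j$. When all epochs except $U_i$ are fixed, the answer is a function $f(U_i,q)$. We call $f$ a *static problem of epoch $i$*.

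**Theorem 1 (Static Simulation).** *Suppose a quantum data structure has advantage at least $\delta$ on this distribution, and let $I\subseteq\{1,\dots,\ell\}$ be nonempty. In each of the following two cases, some static problem of some epoch $i\in I$ has an $(H,S,D)$-scheme with advantage at least $\delta/2$ and $S=t_un_i$:*

*(a) $H=2wt_un_{<i}$ and $D=O(1+t_q/\sqrt{|I|})$.*

*(b) $H=2wt_un_{<i}+S\lg(e|I|)$ and $D=O(1+t_q/|I|)$.*

The proof rests on the following lemma.

**Lemma 1 (Rebalancing).** *Fix a quantum algorithm $\mathcal A$, a memory $M_0$, a set $F$ of addresses, and numbers $W,W',\varepsilon>0$. There is an algorithm $\mathcal B$ making*
$$K=\big\lceil 32\sqrt{WW'}/\varepsilon^2\big\rceil$$
*probes with the following property. Let $\Delta$ be any memory supported in $F$. Suppose the run of $\mathcal A$ on $M_0\oplus\Delta$ has $\operatorname{wt}(\operatorname{supp}\Delta)\le W$ and $\operatorname{wt}(F)\le W'$. Then the expected output of $\mathcal B$ on $\Delta$ is within $\varepsilon$ of the expected output of $\mathcal A$ on $M_0\oplus\Delta$.*

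*Proof of Theorem 1.* Let $M$ be the final memory, and let $A_j$ be the set of cells last changed in epoch $j$. All weights refer to the run of the query on $M$. The sets $A_j$ are disjoint, so some $i\in I$ satisfies
$$\mathbb E\operatorname{wt}(A_i)\le t_q/|I| .$$

The header lists the addresses and final contents of the cells changed after epoch $i$. We pad the list to exactly $t_un_{<i}$ entries, using the final contents of other cells. This takes $2wt_un_{<i}$ bits.

Let $M_0$ be the memory just before epoch $i$, overwritten with the cells of the header. It is determined by the earlier epochs, the random string and the header. Put $\Delta=M\oplus M_0$. Then $\operatorname{supp}\Delta\subseteq A_i$ and $|A_i|\le S$.

For (a), let $F$ be the set of all addresses, $W'=t_q$ and $W=8t_q/(\delta|I|)$.

For (b), draw an independent uniformly random function $\phi$ from the addresses to a set of size $S|I|$. Append the set $\phi(A_i)$ to the header. It has at most $(e|I|)^S$ possible values. Let $F=\phi^{-1}(\phi(A_i))$, which contains $A_i$. Each address outside $A_i$ lies in $F$ with probability at most $1/|I|$, and the run does not depend on $\phi$. Thus $\mathbb E\operatorname{wt}(F)\le2t_q/|I|$. Take $W=W'=16t_q/(\delta|I|)$.

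In both cases, Markov's inequality shows that the weight hypotheses of Lemma 1 fail with probability at most $\delta/8$. The scheme answers $q$ with the algorithm $\mathcal B$ that the lemma provides for the query algorithm of $q$, the memory $M_0$, the set $F$ and $\varepsilon=\delta/4$. Its advantage is at least
$$\delta-\delta/4-2\cdot\delta/8=\delta/2,$$
and it makes the claimed number of probes.

Finally, fix the random string, the function $\phi$ and all other epochs so that the advantage does not decrease. By independence, this does not change the distribution of $(U_i,q)$. ∎

### 4.1 Proof of the Rebalancing Lemma

Let $\mathcal A$ make $T$ probes and act on the space $\mathcal H$. We have $O_{M_0\oplus\Delta}=O_{M_0}O_\Delta$, so $O_{M_0}$ can be absorbed into the unitaries of $\mathcal A$. The run then has the form
$$\psi_{\tau+1}=V_{\tau+1}O_\Delta\psi_\tau\qquad(0\le\tau<T),$$
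where $\psi_0$ and the unitaries $V_\tau$ do not depend on $\Delta$.

Write $O=O_\Delta=\mathrm{Id}-2P$. Here $P$ projects onto the basis states with $y\cdot\Delta(a)=1$. Let $\Pi=\Pi_F$, so that $P\le\Pi$. Put $v=\psi_0\oplus\dots\oplus\psi_{T-1}\in\mathcal H^T$, and let operators act on each summand.

**Rescaling.** Take two memories $\Delta,\Delta'$ supported in $F$, and mark the objects of the second with primes. Since $\langle\psi_{\tau+1},\psi'_{\tau+1}\rangle=\langle O\psi_\tau,O'\psi'_\tau\rangle$, telescoping gives
$$1-\langle\psi_T,\psi'_T\rangle=\langle v,(\mathrm{Id}-OO')v'\rangle. \tag{2}$$
All the projections are diagonal in the same basis, and
$$\mathrm{Id}-OO'=2P(\Pi-P')+2(\Pi-P)P'.$$

Define
$$\lambda=(W'/W)^{1/4},\qquad \Lambda=\lambda P+\lambda^{-1}(\Pi-P),\qquad u=\Lambda v .$$
On the range of $P(\Pi-P')$, the operators $\Lambda$ and $\Lambda'$ act as $\lambda$ and $\lambda^{-1}$. On the range of $(\Pi-P)P'$, they act as $\lambda^{-1}$ and $\lambda$. Therefore
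$$\Lambda(\mathrm{Id}-OO')\Lambda'=\mathrm{Id}-OO',$$
and (2) remains true with $u,u'$ in place of $v,v'$. Rearranged, it says
$$\langle\psi_0,\psi_0\rangle+\langle Ou,O'u'\rangle=\langle\psi_T,\psi'_T\rangle+\langle u,u'\rangle .$$

So the two families $\{\psi_0\oplus Ou\}$ and $\{\psi_T\oplus u\}$, indexed by $\Delta$, have the same Gram matrix. Hence a single unitary $V$ on $\mathcal H\oplus\mathcal H^T$ satisfies
$$V(\psi_0\oplus O_\Delta u)=\psi_T\oplus u\qquad\text{for every }\Delta\text{ supported in }F. \tag{3}$$
If $\Delta$ meets the weight hypotheses, then
$$\|u\|^2\le\lambda^2W+\lambda^{-2}W'=2\sqrt{WW'}. \tag{4}$$

**The algorithm.** $\mathcal B$ acts on $\mathcal H^K\oplus\mathcal H^T$. We call the first $K$ summands the *slots* and $\mathcal H^T$ the *reservoir*. The initial unit vector $\xi$ has $\psi_0/\sqrt K$ in every slot and zero in the reservoir.

In round $k=1,\dots,K$, the algorithm applies $O_\Delta$ to the reservoir, which is one controlled probe. It then applies $V$ to slot $k$ together with the reservoir. At the end it performs the measurement of $\mathcal A$ in each slot, and outputs $1$ on the reservoir.

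Let $\xi^*$ have $\psi_T/\sqrt K$ in every slot and zero in the reservoir. Measuring $\xi^*$ reproduces the output distribution of $\mathcal A$.

By (3), the $K$ rounds map $\xi+u/\sqrt K$ to $\xi^*+u/\sqrt K$, where $u$ is placed in the reservoir. The rounds are unitary, so they map $\xi$ to a unit vector within distance $2\|u\|/\sqrt K$ of $\xi^*$. The expected outputs thus differ by at most $4\|u\|/\sqrt K$. By (4) and the choice of $K$, this is at most $\varepsilon$. ∎

### 4.2 Cell sampling for quantum queries

**Lemma 2.** *Suppose $f$ has an $(H,S,D)$-scheme with advantage $\alpha$. Let $0<p_0\le1$, and let $\sigma\ge6p_0S$ be a positive integer. Then*
$$\alpha\le(4/p_0)^{2D}\left(\operatorname{adv}(f,\,H+2w\sigma)+2^{1-\sigma}\right).$$

*Proof.* For each address $a$, draw an independent bit $z_a$ that equals $1$ with probability $p$. Replace $\Delta_x(a)$ by zero when $z_a=0$, and leave the header unchanged. Let $\Phi(p)$ be the advantage of the scheme on these thinned memories. Then $\Phi(1)=\alpha$.

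Fix $x$ and $q$. Each entry of the thinned oracle is an affine function of one bit $z_a$. The final amplitudes therefore have degree at most $D$ in $z$, and the expected output is a real polynomial in $z$ of degree at most $2D$. Taking expectations shows that $\Phi$ is a polynomial in $p$ of degree at most $2D$.

By Chebyshev's extremal inequality, a real polynomial of degree at most $k$ that is bounded by $1$ on $[-1,1]$ is bounded by $(2y)^k$ at every $y\ge1$. Mapping $[0,p_0]$ affinely onto $[-1,1]$ gives
$$|\Phi(1)|\le(4/p_0)^{2D}\max_{0\le p\le p_0}|\Phi(p)| .$$

It remains to bound $|\Phi(p)|$ for $p\le p_0$. Consider the protocol that sends the header and the nonzero cells of the thinned memory. If there are more than $\sigma$ such cells, it sends none of them. Since $\sigma\ge6pS$, the Chernoff bound shows that this happens with probability at most $2^{-\sigma}$. The message has $H+2w\sigma$ bits after padding.

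The receiver computes the expected output of the scheme on the memory he was sent, and multiplies it by the sign of $\Phi(p)$. His advantage is at least $|\Phi(p)|-2^{1-\sigma}$, and it is at most $\operatorname{adv}(f,H+2w\sigma)$. ∎

## 5 Boolean Polynomial Evaluation

We prove Theorem 2. Put
$$\gamma=wt_u,\qquad \beta=16\gamma,\qquad \ell=\lfloor\log_\beta n\rfloor,\qquad n_i=\beta^i .$$
Epoch $i$ adds independent uniform field elements to the first $n_i$ coefficients. The query is a uniform field element.

Apply Theorem 1(a) with $I=\{i:\ell/2\le i\le\ell\}$. We obtain a static problem $f$ of an epoch with $n_i\ge n^{0.49}$, and a scheme for it with advantage $\delta/2$ and
$$H\le n_i/4,\qquad S=t_un_i,\qquad D=O(1+t_q/\sqrt\ell).$$

**Lemma 3.** $\operatorname{adv}(f,n_i)\le2^{1-3d/8}$.

*Proof.* Epoch $i$ adds a uniform polynomial of degree less than $n_i$ to a fixed polynomial. So the answers $f(x,q)$ are $n_i$-wise independent uniform signs.

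Let $k=n_i$, which is even. Let $Z(x)=\mathbb E_q[f(x,q)g(q)]$ with $|g|\le1$. In the expansion of $\mathbb E Z^k$, a tuple of queries contributes only if each query occurs in it an even number of times. There are at most $k^{k/2}2^{dk/2}$ such tuples. Hence
$$\|Z\|_k\le\sqrt{k/2^d}\le2^{-3d/8}.$$
Now apply (1) with $s=L=k$. ∎

Use Lemma 2 with $p_0=1/(100\gamma)$ and $\sigma=\lceil0.06\,n_i/w\rceil$. For large $n$ we have $H+2w\sigma\le n_i$ and $\sigma\ge d$. Therefore
$$\delta/2\le(400\gamma)^{2D}\left(2^{1-3d/8}+2^{1-d}\right),$$
which gives $D=\Omega(d/\lg\gamma)$.

If $d/\lg\gamma$ exceeds a sufficiently large constant, it follows that $t_q=\Omega(d\sqrt\ell/\lg\gamma)$. Since $\ell=\Theta(\lg n/\lg\gamma)$, this is Theorem 2. Otherwise the claimed bound is $O(1)$, because $d\ge\lg n$. ∎

## 6 Lower Bound for Parity Searching in Butterfly Graphs

### 6.1 Parity Searching in Butterfly Graphs

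We describe the problem of [LWY18] in terms of digit prefixes, and allow weights with several bits. Fix integers $B\geq2$, $\ell$ and $b$. For $s\in[B]^\ell$, let $s_{\le j}$ be the prefix of length $j$.

For $1\le i\le\ell$, the Butterfly graph $G_i$ is defined as follows.

- It has layers $0,\dots,i$. The vertices of layer $j$ are the pairs $(s_{\le i-j},t_{\le j})$.
- For $1\le j\le i$, an edge of level $j$ is a pair $(s_{\le i-j+1},t_{\le j})$. It joins $(s_{\le i-j+1},t_{\le j-1})$ to $(s_{\le i-j},t_{\le j})$.
- The edges of level $j$ that share $(s_{\le i-j},t_{\le j-1})$ form a complete bipartite graph $K_{B,B}$, called a *switch*.

Thus $G_i$ has $n_i=iB^{i+1}$ edges. A pair $(s,t)\in[B]^\ell\times[B]^\ell$ selects one edge of each level, and these edges form a source-to-sink path in $G_i$.

An update assigns a weight in $\{0,1\}^b$ to an edge. A query $(s,t,c)$, with $c\in[b]$, asks for bit $c$ of the XOR of the weights on the $\ell$ selected paths.

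**Hard Distribution.** Epoch $i$ assigns independent uniform weights to all edges of $G_i$, in a fixed order. The query is uniform.

**Theorem 5.** *Let $w$ be sufficiently large and $\ell\le w$. Consider a quantum data structure with constant advantage on this distribution.*

*(a) If $b=1$ and $B\ge(wt_u)^4$, then $t_q=\Omega(\ell^{3/2})$.*

*(b) If $b\ge w^{1/2}$, $t_u\le w^{1/4}$ and $B=w^5$, then $t_q=\Omega(\ell^2)$.*

### 6.2 The Lower Bound

Let $f$ be a static problem of epoch $i$. Regard its data $x$ as one bit on each edge of $b$ disjoint copies of $G_i$. There are $N=bn_i$ such bits. A query selects a path in one copy. Up to a sign that depends only on $q$, the answer $f(x,q)$ is the parity of $x$ on that path.

#### 6.2.1 Batches of Queries

Choose an independent uniform perfect matching in every switch of every copy. We call the result a *routing*. It consists of $m=bB^i$ vertex-disjoint paths, one from each source. Note that $im=N/B$.

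For the $j$-th path, let $q_j$ be a uniformly random query among those that select it. Each path is uniform among the paths from its source. So $q_J$ is a uniform query when $J$ is uniform in $[m]$.

An *$r$-batch* is the family $(q_j)_{j\in R}$ for a uniformly random set $R\subseteq[m]$ of size $r$. Define
$$f^{(r)}\big(x,(q_j)_{j\in R}\big)=\prod_{j\in R}f(x,q_j).$$

The batches of [LWY18] contain all $m$ paths. That choice is not available to us. Our scheme is correct only on average, and its errors could cancel the advantage on a full batch. The next lemma shows that they cannot cancel it at every large batch size.

**Lemma 4.** *For every $\alpha\in(0,1]$ there is $\eta>0$ such that the following holds for all sufficiently large $m$. If $f$ has an $(H,S,D)$-scheme with advantage at least $\alpha$, then for some $r\ge\eta m$, the function $f^{(r)}$ has an $(H,S,rD)$-scheme with advantage at least $e^{-m}$.*

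*Proof.* To answer a batch, run the scheme separately on each of its queries and multiply the outputs.

Let $a_j\in[-1,1]$ be the advantage of the scheme on the particular pair $(x,q_j)$. For fixed $x$ and fixed queries, the runs are independent. So the advantage on the set $R$ is $\prod_{j\in R}a_j$. Also $\mathbb E\sum_ja_j\ge\alpha m$.

Put $\theta=\alpha/8$, and let $R$ contain each index independently with probability $\theta$. We use $1-y\ge e^{-y-y^2}$ for $0\le y\le1/2$, followed by Jensen's inequality:
$$\mathbb E\prod_{j\in R}a_j=\mathbb E\prod_{j=1}^m\big(1-\theta(1-a_j)\big)\ge e^{-\theta(1-\alpha)m-4\theta^2m}=e^{-\theta m+4\theta^2m}.$$

Let $\eta=\theta^2/\ln(1/\theta)$. Markov's inequality applied to $\theta^{|R|}$ gives
$$\Pr[\,|R|<\eta m\,]\le\theta^{-\eta m}(1-\theta+\theta^2)^m\le e^{-\theta m+2\theta^2m}.$$

For large $m$, the sets with $|R|\ge\eta m$ therefore contribute at least $e^{-\theta m}$ to the expectation. So for some $r\ge\eta m$, the expectation conditioned on $|R|=r$ is at least $e^{-\theta m}\ge e^{-m}$. Under this condition, $R$ defines an $r$-batch. ∎

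#### 6.2.2 Low Advantage on Batches

**Lemma 5.** *Let $1\le r\le m$ and $k=ir$. For every $L\ge0$,*
$$\operatorname{adv}(f^{(r)},L)\le\left(\frac{4e(1+L/k)}{B}\right)^{k/2}.$$

*Proof.* The paths of an $r$-batch are disjoint, so together they form a set $E$ of exactly $k$ edges. Up to a sign that depends only on the batch, $f^{(r)}$ is the character $\chi_E(x)=(-1)^{\sum_{e\in E}x_e}$.

A uniform perfect matching of $K_{B,B}$ contains $j$ specified edges with probability at most
$$\frac{(B-j)!}{B!}\le(B!)^{-j/B}\le(e/B)^j .$$
The switches are independent. Hence every particular set $E$ occurs with probability $\pi_E\le(e/B)^k$.

Fix a message. The corresponding function $Z$ in (1) has the form $\sum_Ec_E\chi_E$ with $|c_E|\le\pi_E$. It has degree $k$, and
$$\|Z\|_2^2\le\sum_E\pi_E^2\le(e/B)^k .$$

Bonami's inequality [O'D14, Theorem 9.21] states that $\|Z\|_s\le(s-1)^{k/2}\|Z\|_2$ for every $s\ge2$ and every polynomial $Z$ of degree at most $k$ on the uniform Boolean cube. Take $s=2+L/k$ in (1). Then $2^{L/s}\le2^k$, and the lemma follows. ∎

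*Proof of Theorem 5.* Apply the corresponding part of Theorem 1 with $I=\{i:\ell/2\le i\le\ell\}$. Then apply Lemma 4 with $\alpha=\delta/2$. We obtain an $(H,S,rD)$-scheme for $f^{(r)}$ with advantage at least $e^{-m}$. Here $S\le t_uN$, and $k=ir$ satisfies
$$\eta N/B\le k\le N/B .$$

Set
$$p_0=\frac1{6t_uB},\qquad \sigma=\lceil(N/B)\lg B\rceil,\qquad L=H+2w\sigma .$$
Then $\sigma\ge6p_0S$ and $2^{-\sigma}\le B^{-k}$.

We next bound $L/k$. In both parts $wt_u\le B^{1/4}$, and $n_{<i}\le2n_i/B$. In part (a), this gives
$$\frac Lk\le\frac{4wt_u+4w\lg B}{\eta}=O(B^{1/4}\lg B).$$
In part (b), the additional header bits increase $L/k$ by at most
$$\frac{B\,t_u\lg(e\ell)}{\eta\,b}=O\big(B\,w^{-1/4}\lg w\big).$$
Since $B=w^5$ in part (b), in either case we have $4e(1+L/k)/B\le B^{-1/25}$ for large $w$.

Lemmas 2 and 5 now give
$$e^{-m}\le(24t_uB)^{2rD}\left(B^{-k/50}+2B^{-k}\right)\le3\,B^{4rD-ir/50}.$$
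Take logarithms, divide by $r$, and use $m\le r/\eta$. This yields
$$4D\ge i/50-O(1/\lg B),$$
so $D=\Omega(\ell)$.

Theorem 1 gives $D=O(1+t_q/\sqrt\ell)$ in part (a) and $D=O(1+t_q/\ell)$ in part (b). Both claims follow when $\ell$ exceeds a sufficiently large constant, and they are trivial otherwise. ∎

## 7 Reductions

Each reduction below answers a query by one query to the target problem, followed by classical postprocessing. Such reductions apply without change to quantum data structures.

In each case we fix $B$ and take $\ell$ as large as the size bound $n$ permits. Then $\ell=\Theta(\lg n/\lg B)$, unless this ratio is $O(1)$ and there is nothing to prove. Also $\ell\le\lg n\le w$.

### 7.1 2D Range Parity and 2D Rectangle Stabbing

Read $s$ and $t$ as integers in base $B$, most significant digit first. Fixing a prefix confines an integer to an interval. So the pairs $(s,t)$ that select a given edge form a rectangle $[s_1,s_2)\times[t_1,t_2)$.

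Let $b=1$. For rectangle stabbing, insert the rectangle of an edge when the edge receives weight $1$. The parity of the number of rectangles containing $(s,t)$ is the desired answer.

For range counting, insert instead the four corners $\{s_1,s_2\}\times\{t_1,t_2\}$. The point $(s,t)$ dominates an odd number of them exactly when it lies in the rectangle.

If the inserted points must be distinct, number all potential corners by integers $0\le j<n$. Replace the $j$-th corner $(c_1,c_2)$ by $(c_1n+j,\,c_2n+j)$, and replace the query by $(sn+n-1,\,tn+n-1)$. This preserves dominance.

A Butterfly update now writes at most $4t_u$ cells. Theorem 5(a) with $B=(4wt_u)^4$ proves Theorem 3 for these two problems.

### 7.2 Range Selection

We use the reduction in the proof of [LWY18, Theorem 5]. It applies for every degree $B$, with $b=1$, to update sequences that assign each of the $n'$ edges exactly once. It has the following properties.

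- The array has $O(n'\lg^2n')$ entries.
- Each Butterfly update becomes $O(\lg^2n')$ array updates.
- Each Butterfly query becomes one selection query. Its answer is determined by the query and the parity of the returned position.

The resulting Butterfly data structure writes $t_u'=O(t_u\lg^2n)$ cells per update. Take $B=(wt_u')^4$. Since $w\ge\lg n$, we have $\lg B=O(\lg(wt_u))$. Theorem 5(a) completes the proof of Theorem 3. ∎

### 7.3 Weighted Range Counting

Let $\kappa=\lceil\lg(n+1)\rceil$ and $b=\lfloor w/(2\kappa)\rfloor$. Since $w\ge\lg^3n$, we have $b\ge w^{1/2}$ for large $n$.

When an edge receives the weight $(x_1,\dots,x_b)$, insert the four corners of its rectangle, each with integer weight
$$\sum_{c=1}^bx_c\,2^{(c-1)\kappa}.$$
At most $n$ points are inserted, so no carry passes between the $\kappa$-bit fields of a sum. The lowest bit of the $c$-th field of the sum at $(s,t)$ is therefore the answer to the Butterfly query $(s,t,c)$.

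A Butterfly update writes at most $4w^{1/5}\le w^{1/4}$ cells, for large $w$. Theorem 5(b) gives the lower bound of Theorem 4.

For the upper bound, use the standard range tree of degree $\rho=\lceil w^{1/40}\rceil$ on each axis of the grid. On one axis, call an interval *canonical* if it is the union of an initial run of children of a tree node. Every prefix of the axis is a disjoint union of $O(\log_\rho n)$ canonical intervals. Every coordinate lies in $O(\rho\log_\rho n)$ canonical intervals.

For each product of two canonical intervals, store the total weight that it contains. These sums are initially zero, and both the sums and their addresses fit in a word. A query reads $O(\log_\rho^2n)=O((\lg n/\lg w)^2)$ cells. An update accesses $O(w^{1/20}\lg^2n)$ cells, which is at most $w^{1/5}$ when $w\ge\lg^{20}n$ and $n$ is large. This proves Theorem 4. ∎
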